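# Large deviations for the finite-time Lyapunov exponents of the stochastic 2D Navier–Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 2D Navier–Stokes system on the torus, driven by a white-in-time noise with a power-law spectrum. For every $k$ and every initial state, we prove that the first $k$ finite-time Lyapunov exponents satisfy the full large deviation principle. The rate function is convex and good, and it vanishes only at the Lyapunov spectrum. The moment Lyapunov exponents of all real orders exist and are finite. The proof rests on a bound for the law of finitely many matrix elements of the linearised flow, which we derive from a quantitative controllability property.

## 0 Introduction

Lyapunov exponents measure the sensitivity of a flow to its initial state. They are limits as time goes to infinity, whereas an experiment or a computation returns only their finite-time approximations, which fluctuate. In the physics literature, these fluctuations are described by a *Cramér function*, that is, by the rate function in a large deviation principle (LDP); see [BCFV02]. For products of random matrices and for finite-dimensional stochastic flows, this description is rigorous [LP82, A84, BS88, S19]. A PDE presents an additional difficulty. A tangent vector may move to high frequencies, where it is damped at an arbitrarily large rate.

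This paper deals with the Navier–Stokes system on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, written for the vorticity:
$$
\partial_tw+B(w,w)=\nu\Delta w+\eta,\qquad B(a,b)=\nabla^\perp\Delta^{-1}a\cdot\nabla b. \tag{0.1}
$$
Here $\nu>0$ is arbitrary and $\eta$ is white in time. Let $U_{a,b}$ be the resolving operator, from time $a$ to time $b$, of the linearised equation
$$
\partial_tv=\nu\Delta v-L_wv,\qquad L_wv=B(w,v)+B(v,w). \tag{0.2}
$$
The *finite-time Lyapunov exponents* are the numbers $T^{-1}\log s_i(U_{0,T})$, where $s_1\ge s_2\ge\cdots$ are the singular values. Their study can be divided into four problems:

**(a)** finiteness of the limits $\lambda_i$ as $T\to\infty$;

**(b)** convergence from every initial state;

**(c)** exponential decay of the probability of a deviation;

**(d)** the LDP, which gives the exact rate of that decay.

Building on [HR25], Hairer, Punshon-Smith, Rosati and Yi [HPRY24] proved that $\lambda_1>-\infty$ when the noise has a power-law spectrum. Lian, Liu and Lu [LLL26] and Punshon-Smith and Rosati [PR26] then established the unique ergodicity of the projective process, and [PR26] deduces (b) for the growth of a single tangent vector. The introduction of [PR26] singles out the LDP for finite-time exponents as a difficult open question. It also notes that exponential moments of the Dirichlet quotient of a tangent vector are not available. We solve (a)–(d) for all the exponents, for a class of noises containing that of [PR26].

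**Main Theorem.** *For any $k\ge1$ and any initial state, the vector of the first $k$ finite-time Lyapunov exponents satisfies the LDP in $\mathbb R^k$. The rate function is convex, has compact level sets, does not depend on the initial state, and vanishes only at $(\lambda_1,\dots,\lambda_k)$.*

The main idea comes from the paper of Jakšić, Nersesyan, Pillet and Shirikyan [JNPS21], which derives large deviations and regularity of laws from controllability. In particular, it uses the following principle: if the linearised system is controllable, then a finite-dimensional observable is a submersion of the noise and therefore has a density. The observable in [JNPS21] is the position of a fluid particle. We apply the principle to matrix elements of $U_{a,b}$, with two additions. The bounds are polynomial in all the parameters, and the controls leave the final state of the fluid unchanged. The second feature allows the test vectors to depend on the future of the flow.

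The LDP criterion of [JNPS21] requires a compact phase space, so we replace it by a subadditivity argument. For random matrices, such an argument is due to Sert [S19]. We also borrow the pathwise treatment of Lie brackets from [MP06, HM11], coupling by change of measure (see [W13]), and the log-convexity estimate of [BT73]. The Lie algebra of Section 3.1 was studied by other methods in [BP24, LLL26, PR26]. What we need is a quantitative statement involving brackets of bounded length.

Some questions remain open. We do not treat a noise acting on finitely many modes, and we prove neither strict convexity of the rate function nor a central limit theorem. For a single tangent vector we obtain (c), but (d) only on a half-line.

Section 1 contains the statements and two key propositions. Section 2 derives the theorems from these propositions, which are proved in Sections 3 and 4. Standard estimates are collected in the Appendix.

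### Notation

We write $H$ for the space of real functions in $L^2(\mathbb T^2)$ with zero mean, $\|\cdot\|$ for its norm, and $\|\cdot\|_r$ for the norm of the Sobolev space $H^r$. The pairing $\langle f,g\rangle=\int fg$ is extended bilinearly to complex functions. The real trigonometric basis $\{e_j\}_{j\in\mathbb Z^2\setminus\{0\}}$ is ordered by $|j|$, and $H_m$ is the span of its first $m$ elements. For a finite-dimensional subspace $F\subset H$, we denote by $\mathsf P_F$ the orthogonal projection onto $F$ and put
$$
N(F)=\sup\{\|v\|_7:v\in F,\ \|v\|=1\}.
$$
Constants $C,c>0$ may change from line to line and may depend on $\nu$ and on the noise.

## 1 Main results

### 1.1 Formulations

We impose the following hypothesis throughout.

**(N)** *The force has the form $\eta=\partial_t\xi$, where $\xi(t)=\sum_jb_j\beta_j(t)e_j$ and the $\beta_j$ are independent standard Brownian motions. For some $\alpha>10$, we have $c|j|^{-\alpha}\le b_j\le C|j|^{-\alpha}$.*

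We fix $\sigma=\alpha-\frac12$. Equation (0.1) has a unique stationary measure $\mu$. For the stationary solution, the limits $\lambda_i\in[-\infty,\infty)$ exist almost surely and are deterministic [R82]. We write $w_0=w(0)$ and
$$
X_T=T^{-1}\bigl(\log s_1(U_{0,T}),\dots,\log s_k(U_{0,T})\bigr).
$$

**Theorem 1.1.** *For any $k\ge1$ there is a convex function $I_k:\mathbb R^k\to[0,+\infty]$ with compact level sets for which the following holds.*

**Large deviations.** *For any $r>0$ and any Borel set $\Gamma\subset\mathbb R^k$,*
$$
\begin{aligned}
\liminf_{T\to\infty}T^{-1}\log\inf_{\|w_0\|\le r}\mathbb P\{X_T\in\Gamma\}&\ge-\inf_{\operatorname{int}\Gamma}I_k,\\
\limsup_{T\to\infty}T^{-1}\log\sup_{\|w_0\|\le r}\mathbb P\{X_T\in\Gamma\}&\le-\inf_{\overline\Gamma}I_k .
\end{aligned}
$$
*The same bounds hold for a random initial state independent of $\eta$ such that $\mathbb E\,e^{\gamma\|w_0\|^2}<\infty$ for some $\gamma>0$. This includes the stationary solution.*

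**Zero of the rate function.** *The exponents $\lambda_1,\dots,\lambda_k$ are finite, and $I_k(y)=0$ if and only if $y=(\lambda_1,\dots,\lambda_k)$.*

**Moments.** *For any such initial state and any $p\in\mathbb R^k$, the limit*
$$
\Lambda_k(p)=\lim_{T\to\infty}T^{-1}\log\mathbb E\prod_{i\le k}s_i(U_{0,T})^{p_i}
$$
*exists and is finite. The function $I_k$ is the Legendre transform of $\Lambda_k$.*

The next result concerns one tangent vector. Let $a_*\le\lambda_1$ be the right derivative of $\Lambda_1$ at $p=-1$.

**Theorem 1.2.** *Let $w_0\in H^\sigma$, $v\in H^7\setminus\{0\}$, and $X_T^v=T^{-1}\log\|U_{0,T}v\|$.*

**Concentration.** *For any $\delta>0$ there is $c>0$ such that $\mathbb P\{|X_T^v-\lambda_1|>\delta\}\le e^{-cT}$ for large $T$.*

**Moments.** *For $p>-1$, we have $T^{-1}\log\mathbb E\|U_{0,T}v\|^p\to\Lambda_1(p)$.*

**Large deviations.** *With the rate function $I_1$, the family $X_T^v$ satisfies the LDP lower bound for all open sets and the upper bound for closed subsets of $[a_*,\infty)$.*

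### 1.2 Preliminaries

The two lemmas below are standard and are justified in the Appendix. For an integer $t\ge0$, let $z^t$ solve $\partial_tz=\nu\Delta z+\eta$ with $z(t)=0$. Put
$$
Y_t=1+\sup_{[t,t+1]}\bigl(\|w\|^2+\|z^t\|_\sigma^2\bigr)+\int_t^{t+1}\|w\|_1^2,\qquad \zeta=1+\|w\|_1^{4/3}.
$$
By Hölder's inequality, $\int_t^{t+1}\zeta\le2Y_t^{2/3}$.

**Lemma 1.3.** (i) *For sufficiently small $\gamma>0$, we have $\int e^{\gamma\|w\|^2}d\mu<\infty$ and*
$$
\mathbb E\exp\Bigl(\gamma\sum_{t=0}^nY_t\Bigr)\le\exp\bigl(C\gamma\|w_0\|^2+C(n+1)\bigr). \tag{1.1}
$$

(ii) *For $0<t\le1$,*
$$
\|w(t)\|_\sigma\le C(Y_0/t)^C,\qquad \|w(t)\|_\sigma\le C(\|w_0\|_\sigma+Y_0)^C. \tag{1.2}
$$

(iii) *The law of $w(1)$ has a density $\pi(w_0,\cdot)$ with respect to $\mu$, which is positive almost everywhere. For any $r$, the densities with $\|w_0\|\le r$ form a compact subset of $L^1(\mu)$.*

Given an $m$-dimensional subspace $F$, let $F_t=U_{0,t}F$, and let $J_F(t)$ be the Jacobian of $U_{0,t}:F\to F_t$. The *Dirichlet quotient* of $F_t$ is $Q_F(t)=\sum_i\|u_i\|_1^2$, where $\{u_i\}$ is an orthonormal basis of $F_t$.

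**Lemma 1.4.** (i) *We have*
$$
\|U_{a,b}\|\le\exp\Bigl(C\int_a^b\zeta\Bigr),\qquad \Bigl|\frac d{dt}\log J_F+\nu Q_F\Bigr|\le\frac\nu2Q_F+Cm\zeta. \tag{1.3}
$$
*In particular, all singular values of $U_{a,b}|_{F_a}$ lie between $\exp\bigl(\pm C_m\int_a^b(\zeta+Q_F)\bigr)$.*

(ii) *Let $R\ge2$ and $\|w\|_\sigma\le R$ on $[a,b]$. If $b-a\le R^{-2}$, then*
$$
\|U_{a,b}v\|_r\le C\|v\|_r\quad(0\le r\le7),\qquad \|U_{a,b}v\|_7\le C(b-a)^{-7/2}\|v\|. \tag{1.4}
$$
*If $R^{-2}\le b-a\le1$ and the Jacobian of $U_{a,b}$ on an $m$-dimensional subspace $F$ is at least $e^{-R}$, then*
$$
N(U_{a,b}F)\le C_mR^{14}. \tag{1.5}
$$
*Both assertions also hold for the adjoint $U_{a,b}^*$.*

### 1.3 Scheme of the proofs

The first key result says that a short piece of the flow puts two given subspaces in general position.

**Proposition 1.5.** *For any $m,l\ge1$ there are constants $C$ and $C_p$, $p\ge1$, with the following property. Let $R\ge2$, $\tau=R^{-4}$, and $\|w_0\|_\sigma\le R$. Let $F$ be an $m$-dimensional subspace with $N(F)\le R$. Let $\Gamma\subset H$ be a Borel set, and let $\{W(y),y\in\Gamma\}$ be a Borel family of $l$-dimensional subspaces with $N(W(y))\le R$. Denote by $s_*$ the $\min(m,l)$-th singular value of $\mathsf P_{W(w(\tau))}U_{0,\tau}|_F$. Then, for all $\rho>0$ and $p\ge1$,*
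$$
\mathbb P\{w(\tau)\in\Gamma,\ s_*\le\rho\}\le R^C\rho^{|m-l|+1}\,\mathbb P\{w(\tau)\in\Gamma\}+C_pR^{-p}. \tag{1.6}
$$

By conditioning, (1.6) can be used on any time interval of length $\tau$. The subspace $F$ may then depend on the past, while $\Gamma$ and $W$ may depend on the noise after that interval.

Taking $l$ large in (1.6), we shall obtain the second key result.

**Proposition 1.6.** *For any $m,p\ge1$ and $\gamma>0$ there is $C$ such that, whenever $\dim F=m$,*
$$
\mathbb E\exp\Bigl(p\int_0^1(\zeta+Q_F)\Bigr)\le\exp\Bigl(\gamma\|w_0\|^2+C\log^3\bigl(2+\|w_0\|_\sigma+N(F)\bigr)\Bigr). \tag{1.7}
$$
*If $F=H_m$, the inequality holds for every $w_0\in H$ with the logarithm replaced by $1$.*

To prove the LDP, we first remove short pieces from both ends of a trajectory. This changes $X_T$ very little, except on an event of superexponentially small probability. The remaining block can be made to start and end at bounded states, so that Lemma 1.3(iii) allows us to repeat it many times. Proposition 1.5 ensures that the singular values are almost multiplied at each junction. Thus a deviation that occurs on one long interval can be reproduced, at the same cost per unit time, on all much longer intervals.

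## 2 Large deviations via transversality

In this section we assume Propositions 1.5 and 1.6. Put
$$
f_i(a,b)=\log\|\wedge^iU_{a,b}\|,\qquad f=(f_1,\dots,f_k).
$$
Let $W_i(a,b)$ be the span of the first $i$ right singular vectors of $U_{a,b}$, chosen measurably. For any operator $S$,
$$
\|\wedge^i(U_{a,b}S)\|\ge e^{f_i(a,b)}\,\|\wedge^i(\mathsf P_{W_i(a,b)}S)\|. \tag{2.1}
$$
We equip $\mathbb R^k$ with the maximum norm.

### 2.1 Estimates on long intervals

Fix $A_0,C_0>0$. We call a pair $(w_0,F)$, with $\dim F=m$, *$n$-admissible* if $\|w_0\|^2\le A_0n$ and either $F=H_m$ or $\|w_0\|_\sigma+N(F)\le n^{C_0}$. Let $Z_t=\int_t^{t+1}(\zeta+Q_F)$.

**Lemma 2.1.** (i) *For any $p,\gamma>0$, the quantity $\mathbb E\exp(p\sum_{t\le n}Z_t)$ is at most $e^{C(n+1)}$ times the bound in Proposition 1.6.*

(ii) *For any $M$ there is $A$, and for any $\delta>0$ there is $\varepsilon>0$, such that the following holds for large $n$ and any $n$-admissible pair. With probability at least $1-e^{-Mn}$,*
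$$
\sum_{t\le n}(Y_t+Z_t)\le An,\qquad \sum_{t\in S}Z_t\le\delta n\quad\text{for all }S\subset\{0,\dots,n\}\text{ with }|S|\le\varepsilon n. \tag{2.2}
$$

*Proof.* We apply (1.2), (1.3) and (1.5) on $[t-\frac12,t]$ and obtain
$$
\|w(t)\|_\sigma+N(F_t)\le C(Y_{t-1}+Z_{t-1})^C,\qquad t\ge1. \tag{2.3}
$$
Let $\{\mathcal F_t\}$ be the filtration of the noise, and let $\gamma\le1$ be small. By Proposition 1.6, $\mathbb E(e^{pZ_t}|\mathcal F_t)\le K_t$. Here $K_0$ is the bound in that proposition and
$$
\log K_t=C_{p,\gamma}+\gamma(Y_{t-1}+Z_{t-1}),\qquad t\ge1 .
$$
Hence, for every deterministic set $S$,
$$
\mathbb E\exp\sum_{t\in S}(pZ_t-\log K_t)\le1. \tag{2.4}
$$
Take $S=\{0,\dots,n\}$ and use the Cauchy–Schwarz inequality together with (1.1). Since $p$ and $\gamma$ are arbitrary, this proves (i).

For an admissible pair and large $n$, we have $\log K_0\le(A_0+1)n$. The first inequality in (2.2) thus follows from (i) and (1.1). Next, apply Chebyshev's inequality to (2.4) for each of the $2^{n+1}$ sets $S$. With the required probability,
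$$
p\sum_{t\in S}Z_t\le(M+A+A_0+3)n+C_{p,\gamma}|S|\quad\text{for all }S.
$$
It remains to choose $p$ large and then $\varepsilon$ small. ∎

### 2.2 Cutting and joining trajectories

**Lemma 2.2.** *For any $A_0,M,\delta>0$ there are $A,C_0,\varepsilon>0$ with the following property. Let $n$ be large, $T\in[n,n+1]$, and $\|w_0\|^2\le A_0n$. Then, with probability at least $1-e^{-Mn}$, we have $\sum_{t\le n}Y_t\le An$ and*
$$
|f(0,T)-f(a,b)|\le\delta n,\qquad N(W_i(a,b))\le n^{C_0},\qquad N(W_i(a,T))\le n^{C_0}
$$
*for all $i\le k$ and all integers $a\in[2,\varepsilon n]$, $b\in[(1-\varepsilon)n,n]$.*

*Proof.* It suffices to obtain the error $C_k\delta n$.

*Step 1: Regularity.* Fix $m\ge k$ with $\delta(m-k+1)\ge M+3$, and let $F=H_m$. We work on the event (2.2), taken with $M+1$ in place of $M$ and with $\delta$ divided by the constant $C_m$ of Lemma 1.4(i).

On this event, $|f_i(t,t')|\le CAn$ for $0\le t\le t'\le n+1$. Moreover, $\|w\|_\sigma\le n^{C_0}$ on $[1,n+1]$ by (1.2), and $N(F_t)\le n^{C_0}$ for $t\ge\frac32$ by (1.5).

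The space $W_i(a,b)$ is the image under $U_{a,a+1}^*$ of a subspace on which the Jacobian is at least
$$
\exp\bigl(f_i(a,b)-f_i(a+1,b)\bigr)\ge e^{-CAn}.
$$
Hence (1.5) gives $N(W_i(a,b))\le n^{C_0}$, after increasing $C_0$. The same argument applies to $W_i(a,T)$ and, in forward time, to $U_{0,b}W_i(0,b)$.

*Step 2: The upper bound and the right end.* Submultiplicativity, (1.3) and (2.2) give $f_i(0,T)\le f_i(a,b)+C_k\delta n$.

By Step 1, the pair $(w(b),U_{0,b}W_i(0,b))$ is $n$-admissible, with $A$ in place of $A_0$. We apply Lemma 2.1(ii) to it conditionally on $\mathcal F_b$, decreasing $\varepsilon$ if necessary. It follows that $f_i(0,T)\ge f_i(0,b)-C_k\delta n$ outside an event of probability $e^{-(M+1)n}$.

*Step 3: The left end.* Choose $R=e^{\theta n}$ with $\theta>0$ so small that the factor $R^C$ in (1.6) is at most $e^n$. We apply Proposition 1.5 on $[a-\tau,a]$ to the subspaces $F_{a-\tau}$ and $W_i(a,b)$, with $\rho=e^{-\delta n}$ and $p$ large. By the choice of $m$, we have $s_*>e^{-\delta n}$ outside an event of probability $2e^{-(M+2)n}$.

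The singular values of $U_{0,a-\tau}|_F$ are at least $e^{-\delta n}$. Thus (2.1) yields $f_i(0,b)\ge f_i(a,b)-2k\delta n$. A union bound over $a$, $b$ and $i$ completes the proof. ∎

**Lemma 2.3.** *Fix $A_0,C_0,M,\delta>0$, and let $n$ be large. Let $(w_0,F)$ be $n$-admissible with $\dim F=i$, and let $T\ge3$. Let $E$ be an event, determined by $w(2)$ and the noise after time $2$, on which $N(W_i(2,T))\le n^{C_0}$. Then $\mathbb P\{\int_0^2\zeta>\delta n\}\le e^{-Mn}$ and, for $0<\rho\le1$,*
$$
\mathbb P\bigl(E\cap\{\log J_F(T)<f_i(2,T)-\delta n+i\log\rho\}\bigr)\le\rho\,\mathbb P(E)+e^{-Mn}.
$$

*Proof.* The first bound follows from (2.2). Let $C$ be the constant in (1.6) for $m=l=i$, and put $R=\exp(\delta n/(2iC))$. By Lemmas 1.4 and 2.1, outside an event of probability $e^{-(M+1)n}$ we have
$$
\log J_F(2-\tau)\ge-\delta n/2,\qquad \|w(2-\tau)\|_\sigma+N(F_{2-\tau})\le R.
$$
Apply (1.6) on $[2-\tau,2]$ with $W=W_i(2,T)$, with $\rho R^{-C}$ in place of $\rho$, and with $p$ large. If $s_*>\rho R^{-C}$, then (2.1) gives the required lower bound for $J_F(T)$. ∎

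### 2.3 Proof of the LDP

The vector $\bar X_T=f(0,T)/T$ consists of the partial sums of the components of $X_T$. It therefore suffices to study $\bar X_T$. Fix $A_0>0$ and define
$$
I(y)=\sup_{\delta>0}\ \liminf_{T\to\infty}\Bigl(-T^{-1}\log\sup_{\|w_0\|^2\le A_0T}\mathbb P\{|\bar X_T-y|<\delta\}\Bigr).
$$

*Step 1: Upper bound.* The function $I$ is lower semicontinuous, and a covering argument gives the upper bound for compact sets. Lemmas 1.4(i) and 2.1 give exponential tightness, uniformly for $\|w_0\|^2\le A_0T$. The upper bound therefore holds for all closed sets.

*Step 2: Extraction of a block.* Suppose that $I(y)<\infty$. Fix $M>I(y)+2$ and a small $\delta>0$. Take $A,C_0,\varepsilon$ from Lemma 2.2, and decrease $\varepsilon$ so that $\varepsilon(|y|+M)\le\delta/10$. Choose $r$ with $A/r^2\le\varepsilon/4$, so large that the ball $\{\|w\|\le r\}$ also contains the initial states under consideration. For $D>1$, let
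$$
G=\bigl\{w':\ \mu\{w:\pi(w,w')\ge1/D\}\ge3/4\bigr\}.
$$
As $D\to\infty$, we have $\mu(G)\to1$. Lemma 1.3(iii) shows that, uniformly for $\|w_0\|\le r$,
$$
\mu\{\pi(w_0,\cdot)<1/D\}\to0,\qquad \mathbb P\{\pi(w_0,w(1))>D\ \text{ or }\ w(1)\notin G\}\to0.
$$
We fix $D$ so that the first quantity is at most $1/4$ and the second is at most a number $\gamma$ satisfying $2\gamma^{\varepsilon/2}\le e^{-M}$. The Chapman–Kolmogorov relation then gives
$$
\mathbb P\{w(2)\in\cdot\,\}\ge(2D^2)^{-1}\mu(\,\cdot\cap G)\qquad\text{for }\|w_0\|\le r. \tag{2.5}
$$

Let $n=\lfloor T\rfloor$. On the event of Lemma 2.2, the inequality $\|w(t)\|>r$ holds for at most $\varepsilon n/4$ integers $t\le n$. By the choice of $\gamma$, outside a further event of probability $e^{-Mn}$ there are integers $a\in[2,\varepsilon n]$ and $b\in[(1-\varepsilon)n,n]$ such that
$$
\pi(w(a-1),w(a))\le D,\qquad w(a)\in G,\qquad \|w(b)\|\le r.
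$$
Let $E_h$ be the event defined by the conditions
$$
\begin{gathered}
w_0\in G,\qquad \|w(h)\|\le r,\qquad |f(0,h)-hy|\le4\delta h,\\
\sum_{t<h}Y_t\le2Ah,\qquad N(W_i(0,h))\le h^{C_0+1}\quad(i\le k).
\end{gathered}
$$
Write $\mathbb P_\mu$ for the law of the stationary process. The Markov property gives
$$
\mathbb P\{|\bar X_T-y|<\delta\}\le Dn^2\max_{(1-2\varepsilon)n\le h\le n}\mathbb P_\mu(E_h)+2e^{-Mn}.
$$
By the definition of $I$, there are consequently arbitrarily large $h$ for which
$$
\mathbb P_\mu(E_h)\ge e^{-h(I(y)+3\delta)}. \tag{2.6}
$$

*Step 3: Repetition of the block.* Let $F^i=H_i$ for $i\le k$. Suppose that, at some integer time $t$, we have $\|w(t)\|\le r$ and the pairs $(w(t),F_t^i)$ are $h$-admissible. By (2.5), the event $E_h$ shifted to $[t+2,t+2+h]$ has conditional probability at least $(2D^2)^{-1}\mathbb P_\mu(E_h)$.

We apply Lemma 2.3 with $n=h$ and $\rho=1/(2k)$, for each $i\le k$. In view of (2.6), the terms $e^{-Mh}$ are negligible. Put $t'=t+2+h$. With conditional probability at least $(8D^2)^{-1}\mathbb P_\mu(E_h)$, the shifted event occurs and
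$$
hy_i-C_k\delta h\le\log\frac{J_{F^i}(t')}{J_{F^i}(t)}\le f_i(t,t')\le hy_i+C_k\delta h,\qquad i\le k. \tag{2.7}
$$

On this event $\|w(t')\|\le r$. By (2.7) and (1.3), the Jacobian of $U_{t'-1/2,t'}$ on $F^i_{t'-1/2}$ is at least $e^{-Ch}$. Estimates (1.2) and (1.5) then give
$$
\|w(t')\|_\sigma+N(F^i_{t'})\le h^{C_1},
$$
where $C_1$ does not depend on $t$ or $h$. We may use $\max(C_0+1,C_1)$ as the exponent in the definition of admissibility. The pairs are then $h$-admissible at time $t'$, and the construction can be repeated indefinitely.

*Step 4: Lower bound and convexity.* Let $I(y),I(y')<\infty$ and $\theta\in[0,1]$. We carry out Step 2 for both points with the same constants, and obtain lengths $h\le h'$. We fill $[0,\theta T]$ with blocks of the first kind and the rest of $[0,T]$ with blocks of the second kind. The uncovered final piece has bounded length. By Lemma 2.1, its contribution is bounded independently of $T$ with conditional probability at least $1/2$.

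We now sum (2.7). The Jacobians multiply, the functions $f_i$ are subadditive, and $\log J_{F^i}(T)\le f_i(0,T)$. Hence both $\bar X_T$ and $(T^{-1}\log J_{F^i}(T))_{i\le k}$ lie within $C_k\delta+o(1)$ of $\theta y+(1-\theta)y'$, with probability at least
$$
\exp\bigl(-T\bigl(\theta I(y)+(1-\theta)I(y')+4\delta\bigr)\bigr).
$$
Here $h$ is large, $T\to\infty$, and the estimate is uniform for $\|w_0\|\le r$.

Taking $y=y'$ gives the LDP lower bound. The general case shows that $I$ is convex. Since the lower bound at $w_0=0$ holds with the function $I$ built from any $A_0$, that function does not depend on $A_0$. Its level sets are compact by exponential tightness.

For a random initial state, we have $\mathbb P\{\|w_0\|^2>A_0T\}\le Ce^{-\gamma A_0T}$ with $A_0$ arbitrary, so the upper bound persists. The lower bound follows by restricting $w_0$ to a ball. Finally, Lemma 2.1(i) provides the moment condition in Varadhan's lemma. The assertion about $\Lambda_k$ follows from that lemma and the convexity of $I$; see [DZ98, Theorem 4.5.10].

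### 2.4 The zero of the rate function

Exponential tightness for the stationary solution shows that $\bar\lambda_i=\lambda_1+\dots+\lambda_i$ is finite. Let $\dim F=i$, and suppose that either $F=H_i$ or $\|w_0\|_\sigma+N(F)<\infty$. We claim that for any $\delta>0$ there is $c>0$ such that, for large $T$,
$$
\mathbb P\bigl\{(\bar\lambda_i-\delta)T\le\log J_F(T)\le f_i(0,T)\le(\bar\lambda_i+\delta)T\bigr\}\ge1-e^{-cT}. \tag{2.8}
$$
Together with the LDP, this shows that $I$ vanishes exactly at $(\bar\lambda_1,\dots,\bar\lambda_k)$, and so completes the proof of Theorem 1.1.

*Step 1: One block.* Let $\mathcal C$ be the set of pairs with $\|w_0\|_\sigma+N(F)\le R_0$. We first show that the probability in (2.8), with $T=h\in\mathbb N$, tends to $1$ uniformly on $\mathcal C$.

By Lemma 1.3(iii), the laws of $w(2)$ are uniformly absolutely continuous with respect to $\mu$. Hence $f_i(2,h)/h\to\bar\lambda_i$ in probability, uniformly on $\mathcal C$. By Lemma 2.2, $N(W_i(2,h))\le h^{C_0}$ with probability tending to $1$. It remains to apply Lemma 2.3 with $\rho=1/h$, and to note that $f_i(0,h)\le f_i(2,h)+Ci\int_0^2\zeta$.

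*Step 2: Many blocks.* Let $n=\lfloor T\rfloor$. We work on the event (2.2) with $M=1$, and assume that $\varepsilon|\bar\lambda_i|\le\delta$. By (2.3), we can choose $R_0$ so that $(w(t),F_t)\notin\mathcal C$ for at most $\varepsilon n/4$ integers $t\le n$.

Call a block $[t,t+h]$ *bad* if the inequalities in (2.8) fail for it, with $F_t$ in place of $F$. Fix $h$ so large that a block starting in $\mathcal C$ is bad with conditional probability at most $\gamma$, where $2\gamma^{\varepsilon/4}\le e^{-1}$.

There are $h$ ways to divide time into consecutive blocks of length $h$. For one of them, at most $\varepsilon n/(4h)$ blocks start outside $\mathcal C$. For each of them, the probability that at least $\varepsilon n/(4h)$ blocks start in $\mathcal C$ and are bad is at most $2e^{-n/h}$.

Thus, outside an event of exponentially small probability, there is a division in which the bad blocks and the two end pieces meet at most $\varepsilon n$ unit intervals. By (1.3) and (2.2), these intervals lower $\log J_F$, or raise the upper bound for $f_i$, by at most $C\delta n$. Summing over the other blocks gives (2.8) with $C\delta$ in place of $\delta$. ∎

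### 2.5 Proof of Theorem 1.2

Let $F$ be the line spanned by $v$, which we normalise to have norm $1$. Concentration is the case $i=1$ of (2.8). Steps 3 and 4 of Section 2.3 apply with $F^1=F$ and give the LDP lower bound. That bound implies
$$
\liminf_{T\to\infty} T^{-1}\log\mathbb E\|U_{0,T}v\|^p\ge\Lambda_1(p)\quad\text{for all }p.
$$
For $p\ge0$, the opposite inequality is obvious.

Let $-1<p<0$ and $n=\lfloor T\rfloor$. By Lemmas 2.1 and 2.2, outside an event of probability $2e^{-Mn}$ we have
$$
N(W_1(2,T))\le n^{C_0},\qquad |f_1(2,T)|+|\log J_F(T)|\le A'n .
$$
By Lemma 2.1(i), the exceptional event contributes at most $e^{Cn-Mn/2}$ to the expectation, with $C$ independent of $M$.

Let $E_j$ be the event on which $N(W_1(2,T))\le n^{C_0}$ and $j\le f_1(2,T)<j+1$. For any $M'$ and all integers $q\ge0$, Lemma 2.3 gives
$$
\mathbb P\bigl(E_j\cap\{\log J_F(T)<j-\delta n-q\}\bigr)\le e^{-q}\,\mathbb P(E_j)+e^{-M'n}.
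$$
We sum over $|j|,q\le2A'n$, take $M'$ large, and use $|p|<1$. This yields
$$
\mathbb E\|U_{0,T}v\|^p\le Ce^{\delta n}\,\mathbb E\,e^{pf_1(2,T)}+2e^{Cn-Mn/2}.
$$
Theorem 1.1, applied to the initial state $w(2)$, now gives the moment assertion.

For $a\ge a_*$, we have $I_1(a)=\sup_{p>-1}(pa-\Lambda_1(p))$. The LDP upper bound on $[a_*,\infty)$ therefore follows from Chebyshev's inequality. ∎

## 3 Image of the noise under the linearised flow

In this section we prove Proposition 1.5. Exponents denoted by $C$ depend only on $m$, $l$ and $\alpha$. We may assume that $R$ is large, so that constant factors can be absorbed into powers of $R$.

### 3.1 Brackets of length four

Let $v_1,\dots,v_m$ and $\varphi_1,\dots,\varphi_l$ have $H^7$ norms at most $CR$. Let $(c_{ii'})$ be a real matrix of Euclidean norm $1$. For an operator $X$, put
$$
g_X=\sum_{i,i'}c_{ii'}\langle Xv_i,\varphi_{i'}\rangle. \tag{3.1}
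$$

**Lemma 3.1.** *Suppose that $\sum c_{ii'}\varphi_{i'}\otimes v_i$ has norm at least $1/2$ in $L^2(\mathbb T^2\times\mathbb T^2)$. Then there are basis functions $a_1,\dots,a_4$, with frequencies at most $R^C$, such that*
$$
|g_X|\ge R^{-C}\quad\text{for }X=[[[L_{a_1},L_{a_2}],L_{a_3}],L_{a_4}].
$$

*Proof.* *Step 1: High-frequency commutators.* Let $\epsilon_j=e^{\mathrm ij\cdot x}$, $L_K=L_{\epsilon_K}$, and $K\wedge j=K_1j_2-K_2j_1$. Then
$$
L_K\epsilon_j=a(K,j)\,\epsilon_{j+K},\qquad a(K,j)=(K\wedge j)\bigl(|K|^{-2}-|j|^{-2}\bigr).
$$
Take $n\in\{(1,0),(0,1),(1,1),(1,-1)\}$, a vector $q\in\mathbb Z^2$, and an integer $\ell>|q|$. Put $K=\ell n$, $K'=q-K$, $p=j+q$, and $\omega=1+|j|+|q|$. We claim that
$$
\ell\,[L_{K'},L_K]\,\epsilon_j=\Bigl(\frac{4(n\wedge j)(n\wedge p)(n\cdot p)}{|n|^4|j|^2}+O(\omega^4/\ell)\Bigr)\epsilon_p. \tag{3.2}
$$
For $\ell\le C\omega$, this follows from $|a(K,j)|\le|K|/|j|+|j|/|K|$. For $\ell\ge C\omega$, we have
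$$
a(K,j)=-\frac{K\wedge j}{|j|^2}+O(\omega/\ell)
$$
and
$$
a(K',K+j)=\frac{(K'\wedge p)(|p|^2-2p\cdot K')}{|K'|^2|p-K'|^2}=-\frac{2(K\wedge p)(K\cdot p)}{|K|^4}+O(\omega^3/\ell^3).
$$
Exchanging $K$ and $K'$ changes the sign of the leading term of the product. This proves (3.2).

Identify $\mathbb Z^2$ with $\mathbb Z+\mathrm i\mathbb Z$. Then
$$
(n\wedge j)(n\wedge p)(n\cdot p)=-\tfrac18(\bar nj-n\bar j)(\bar n^2p^2-n^2\bar p^2).
$$
A binary cubic form is determined by its values in our four directions. We may therefore extract the coefficients of $\bar n^3$ and $\bar n^2n$ by taking fixed linear combinations of the operators (3.2). These combinations approximate, with the same error, the operators
$$
\epsilon_j\mapsto(p^2/\bar j)\,\epsilon_p,\qquad \epsilon_j\mapsto(p^2/j)\,\epsilon_p.
$$
Let $\mathsf D$ and $\bar{\mathsf D}$ be the Fourier multipliers with symbols $j$ and $\bar j$. The two operators above are $S_{\epsilon_q}$ and $S'_{\epsilon_q}$, where
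$$
S_\phi v=\mathsf D^2(\phi\,\bar{\mathsf D}^{-1}v),\qquad S'_\psi v=\mathsf D^2(\psi\,\mathsf D^{-1}v).
$$

*Step 2: A non-local commutator.* Let $\phi$ and $\psi$ be smooth functions with disjoint supports. Since $\mathsf D^{-1}\mathsf D^2=\mathsf D$ is local, we have $S'_\psi S_\phi=0$. Consequently,
$$
g_{[S_\phi,S'_\psi]}=\iint\phi(x)\psi(y)\,\mathcal G(x-y)\,\mathcal T(x,y)\,dx\,dy,
$$
where $\mathcal G$ is the convolution kernel of $\bar{\mathsf D}^{-1}\mathsf D^2$ and
$$
\mathcal T(x,y)=\sum_{i,i'} c_{ii'}(\mathsf D^2\varphi_{i'})(x)\,(\mathsf D^{-1}v_i)(y).
$$
The kernel $\mathcal G$ is obtained by applying $\mathsf D^3$ to the Green function of $-\Delta$. It is annihilated by $\bar{\mathsf D}$ away from the origin. Thus $\overline{\mathcal G}$ is an elliptic function with a single pole, of order three, and it has three zeros counted with multiplicity.

The hypothesis and the Cauchy–Schwarz inequality in Fourier variables give $\|\mathcal T\|_{L^2}\ge cR^{-2}$. The Lipschitz constant of $\mathcal T$ is at most $CR^2$. We can therefore find $(x_0,y_0)$ such that $|\mathcal T(x_0,y_0)|\ge cR^{-2}$ and $x_0-y_0$ is at distance at least $cR^{-4}$ from the pole and the zeros of $\mathcal G$.

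At this point $|\mathcal G\mathcal T|\ge R^{-C}$, and near it the gradient of $\mathcal G\mathcal T$ is at most $R^C$. Let $\phi$ and $\psi$ be non-negative bump functions of integral $1$, centred at $x_0$ and $y_0$, whose radius is a sufficiently large negative power of $R$. Then
$$
|g_{[S_\phi,S'_\psi]}|\ge R^{-C}.
$$

*Step 3: Return to brackets.* Expand $\phi$ and $\psi$ in Fourier series. Each fixed Sobolev norm of these functions is bounded by a power of $R$, and the term indexed by $(q,q')$ grows at most polynomially in $q$ and $q'$. Hence there are $|q|,|q'|\le R^C$ such that
$$
|g_{[S_{\epsilon_q},S'_{\epsilon_{q'}}]}|\ge R^{-C}.
$$
Replace both operators by their approximations from Step 1. The symbol of the commutator changes by $O((1+|j|+|q|+|q'|)^8/\ell)$. Since $v_i$ and $\varphi_{i'}$ are bounded in $H^4$ by $CR$, the value of $g$ changes by at most $R^C/\ell$.

Taking $\ell$ to be a large power of $R$, we find a bracket $X=[[L_{K_1},L_{K_2}],[L_{K_3},L_{K_4}]]$ with $|K_i|\le R^C$ and $|g_X|\ge R^{-C}$. Jacobi's identity and passage to the real basis complete the proof. ∎

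### 3.2 Controllability with polynomial cost

Let $\{u_i\}_{i\le m}$ and $\{u'_{i'}\}_{i'\le l}$ be orthonormal families with $H^7$ norms at most $R$. For a path $w$ on $[0,\tau]$, define
$$
\mathcal M(w)=\bigl(\langle U_{0,\tau}u_i,u'_{i'}\rangle\bigr)\in\mathbb R^d,\qquad d=ml.
$$
Put $v_i(t)=U_{0,t}u_i$ and $\varphi_{i'}(t)=U_{t,\tau}^*u'_{i'}$. The derivative of $\mathcal M$ with respect to the path is
$$
\mathcal M'(w)h=-\Bigl(\int_0^\tau\langle L_{h(t)}v_i(t),\varphi_{i'}(t)\rangle\,dt\Bigr). \tag{3.3}
$$
Consider paths with $\sup\|w\|_\sigma\le5R$. By (1.4) and (5.1), on this set $\mathcal M$ is bounded by a constant, while $\mathcal M'$ is bounded and Lipschitz with constant $R^C$ for the norm of $C([0,\tau],H^\sigma)$.

**Lemma 3.2.** *There is a deterministic family $\mathcal H$ of at most $R^C$ smooth functions, supported in $0<t<\tau/2$ and bounded by $R^C$ in $C^1([0,\tau],H^{\alpha+2})$, with the following property. If $\|w_0\|_\sigma\le R$, then, with probability at least $1-C_pR^{-p}$,*

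(i) *$\sup_{[0,\tau]}\|w\|_\sigma\le3R$;*

(ii) *for any families $\{u_i\}$, $\{u'_{i'}\}$ as above, there are $h_1,\dots,h_d\in\mathcal H$ such that the matrix with columns $\mathcal M'(w)h_1,\dots,\mathcal M'(w)h_d$ has least singular value at least $R^{-C}$.*

*Proof.* *Step 1: Deterministic bounds.* With the required probability, $\sup_{[0,1]}\|z^0\|_\sigma\le R$. Duhamel's formula gives
$$
\|w(t)\|_\sigma\le2R+C\sqrt\tau\sup_{[0,t]}\|w\|_\sigma^2,
$$
and (i) follows by continuity. The functions $v_i$ and $\varphi_{i'}$ are then bounded by $CR$ in $H^7$, and they are Lipschitz in $H^5$ with constant $CR^2$. In particular, they stay within $CR^{-2}$ of $u_i$ and $u'_{i'}$ in $H$. Lemma 3.1 thus applies at each time, for every unit matrix $(c_{ii'})$.

Define $g_X(t)$ by (3.1). Let $X$ be a nested bracket of at most three operators $L_a$, with frequencies as in Lemma 3.1. Then
$$
\dot g_X(t)=\nu g_{[X,\Delta]}(t)-\Phi_t(w(t)),\qquad \Phi_t(y):=g_{[X,L_y]}(t).
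$$
By (5.1), the function $g_{[X,\Delta]}$ and the functional $\Phi_t\in(H^7)^*$ are bounded and Lipschitz in $t$, with constant $R^C$. The same is true of $g_X$ for brackets of length at most four. Finally, since $\sigma-2>7$, the path $w-\xi$ is Lipschitz in $H^7$ with constant $R^C$.

*Step 2: Removal of one bracket.* Let $\delta$ be a large negative power of $R$, and let $J=\lceil\delta^{-1/4}\rceil$. Take $t_0\in\delta\mathbb Z$ such that $[t_0,t_0+2J\delta]\subset[0,\tau/2]$, and put $t_q=t_0+2q\delta$ for $0\le q<J$. By Step 1,
$$
g_X(t_q+2\delta)-2g_X(t_q+\delta)+g_X(t_q)=-\Phi_{t_0}(\Xi_q)+O(R^CJ\delta^2), \tag{3.4}
$$
where
$$
\Xi_q=\int_{t_q}^{t_q+\delta}\bigl(\xi(t+\delta)-\xi(t)\bigr)dt=(2\delta^3/3)^{1/2}\sum_jb_j\gamma_{qj}e_j.
$$
The variables $\gamma_{qj}$ are independent and standard normal.

Fix a frequency $j'$. The standard moment inequality for sums of independent centred vectors shows that, with probability at least $1-C_p\delta^p$ for every $p$,
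$$
\Bigl\|\frac1J\sum_q\gamma_{qj'}\sum_jb_j\gamma_{qj}e_j-b_{j'}e_{j'}\Bigr\|_7\le J^{-1/4},\qquad \frac1J\sum_q|\gamma_{qj'}|\le2.
$$
We require these inequalities for all $t_0$ and all $|j'|\le R^C$. The resulting event depends only on the noise.

Multiply (3.4) by $\gamma_{qj'}$, average over $q$, and use $b_{j'}\ge R^{-C}$. This bounds $\Phi_{t_0}(e_{j'})$. The Lipschitz estimate extends the bound to all times, and we obtain
$$
\sup_{[0,\tau/2]}|g_{[X,L_{e_{j'}}]}|\le R^C\Bigl(\delta^{-3/2}\sup_{[0,\tau/2]}|g_X|+\delta^{1/16}\Bigr). \tag{3.5}
$$
The exponent $C$ here does not depend on the choice of $\delta$.

*Step 3: Choice of the controls.* Start from the bracket given by Lemma 3.1 and apply (3.5) three times, with successively smaller values of $\delta$. This yields a basis function $e$, of frequency at most $R^C$, such that $\sup_{[0,\tau/2]}|g_{L_e}|\ge R^{-C}$.

Divide $[0,\tau/2]$ into equal intervals whose length is a large negative power of $R$. On one of them, $g_{L_e}$ has constant sign and modulus at least $R^{-C}$. Let $\mathcal H$ consist of the products of a standard bump function on one of these intervals with a basis function of frequency at most $R^C$.

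By (3.3), for every unit vector $c\in\mathbb R^d$ there is $h\in\mathcal H$ with $|c\cdot\mathcal M'(w)h|\ge R^{-C}$. Choose $h_1,\dots,h_d$ successively, each time taking $c$ orthogonal to the columns already chosen. The determinant is then at least $R^{-Cd}$ in modulus, and the columns are bounded by $R^C$. This proves (ii). ∎

### 3.3 Proof of Proposition 1.5

Choose orthonormal bases of $F$ and $W(w(\tau))$ measurably, so that $s_*$ is the least singular value of the $m\times l$ matrix $\mathcal M(w)$.

Let $\mathcal Z$ be the set of $m\times l$ matrices of norm at most $C$ whose least singular value is at most $\rho\le1$. Then
$$
\operatorname{Leb}(\mathcal Z)\le C\rho^{|m-l|+1}. \tag{3.6}
$$
Indeed, suppose that $m\ge l$, and take a $\rho$-net of $C\rho^{1-l}$ points in the unit sphere of $\mathbb R^l$. Each matrix in $\mathcal Z$ sends one of these points to a vector of length at most $C\rho$. For a given point, this restricts the matrix to a set of measure $C\rho^m$.

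Fix $h_1,\dots,h_d\in\mathcal H$. Let $\mathcal E$ be the set of paths such that
$$
\sup\|w\|_\sigma\le3R,\qquad w(\tau)\in\Gamma,\qquad \mathcal M(w)\in\mathcal Z,
$$
and the conclusion of Lemma 3.2(ii) holds for this particular tuple. There are at most $R^C$ tuples, so it suffices to show that
$$
\mathbb P\{w\in\mathcal E\}\le R^C\operatorname{Leb}(\mathcal Z)\,\mathbb P\{w(\tau)\in\Gamma\}+e^{-cR}. \tag{3.7}
$$

*Step 1: A control that preserves the final state.* For $x\in\mathbb R^d$, let $h^x=\sum x_ih_i$. We cannot simply shift the path by $h^x$, because $L_wh^x$ need not belong to $H^\alpha$. We therefore correct the shift at high frequencies.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\tau/2]$, and satisfying $\chi(\tau)=0$ and $|\dot\chi|\le C/\tau$. Let $\Pi$ be the projection onto frequencies greater than $K$, where $K$ is a large power of $R$. Let $\tau'$ be the minimum of $\tau$ and the first time when $\|w\|_\sigma=4R$. On $[0,\tau']$, consider the equation
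$$
\psi(t)=h^x(t)-\int_0^te^{\nu(t-t')\Delta}\,\Pi\bigl(L_w\psi+\chi B(\psi,\psi)\bigr)(t')\,dt'. \tag{3.8}
$$
Since $\alpha-(\sigma-1)=3/2$, we have
$$
\int_0^\infty\|e^{\nu t\Delta}\Pi\|_{H^{\sigma-1}\to H^\alpha}\,dt\le CK^{-1/2}.
$$
Let $|x|\le x_*$, where $x_*$ is a large negative power of $R$, to be chosen after $K$. By (5.2) and the contraction principle, (3.8) has a unique solution in the unit ball of $C([0,\tau'],H^\alpha)$. This solution is adapted and is $C^1$ in $x$. It satisfies
$$
\|\psi\|_\alpha\le R^C|x|,\qquad \|\partial_{x_i}\psi-h_i\|_\alpha\le R^CK^{-1/2}, \tag{3.9}
$$
with $C$ independent of $K$.

A direct computation shows that $w+\chi\psi$ solves (0.1) on $[0,\tau']$ with the additional force
$$
\kappa^x=\dot\chi\psi+\chi\Bigl(\partial_th^x-\nu\Delta h^x+(1-\Pi)\bigl(L_w\psi+\chi B(\psi,\psi)\bigr)\Bigr).
$$
We have $\|\kappa^x\|_\alpha\le R^CK^{3/2}|x|$. Set $\kappa^x=0$ after time $\tau'$, and let $w^x$ be the solution of (0.1) with the force $\eta+\kappa^x$.

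Suppose that $w^x\in\mathcal E$ for some $x$. Then $\|w\|_\sigma<4R$ on $[0,\tau']$, and so $\tau'=\tau$. Consequently, $w^{x'}(\tau)=w(\tau)\in\Gamma$ for all $|x'|\le x_*$. In particular, the subspace $W$ is the same for all these paths.

*Step 2: Change of measure.* By (N), for small $x_*$ we have
$$
\int_0^\tau\sum_jb_j^{-2}\langle\kappa^x,e_j\rangle^2\,dt\le R^{-1}.
$$
By Girsanov's theorem, $w^x$ has the law of $w$ under a measure $\mathbb P^x=\mathcal D_x\mathbb P$. The exponential martingale inequality gives $\mathbb P^x\{\mathcal D_x>2\}\le e^{-cR}$. Therefore
$$
\mathbb P\{w\in\mathcal E\}\le2\,\mathbb P\{w^x\in\mathcal E\}+e^{-cR}. \tag{3.10}
$$

*Step 3: Change of variables.* Fix a realisation of the noise for which $w^{\bar x}\in\mathcal E$ for some $\bar x$. Let $S$ be the matrix with columns $\mathcal M'(w^{\bar x})h_i$. Its least singular value is at least $R^{-C}$.

Since $\chi h_i=h_i$, estimate (3.9) shows that the derivative of $x\mapsto\mathcal M(w^x)$ differs from $S$ by at most $R^C(K^{-1/2}+x_*)$ throughout the ball $|x|\le x_*$. We choose $K$, and then $x_*$, so that this error is less than half the least singular value of $S$. The map is then injective on the ball, and its Jacobian is at least $R^{-C}$. Hence, for every realisation,
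$$
\operatorname{Leb}\{|x|\le x_*:w^x\in\mathcal E\}\le R^C\operatorname{Leb}(\mathcal Z)\,\mathbb 1_{\{w(\tau)\in\Gamma\}}.
$$
Averaging (3.10) over the ball gives (3.7). Together with (3.6) and Lemma 3.2, this proves (1.6). ∎

## 4 Exponential moments of the Dirichlet quotient

We now prove Proposition 1.6. Since $\int_0^1\zeta\le2Y_0^{2/3}$, estimate (1.1) and the Cauchy–Schwarz inequality allow us to omit $\zeta$ from (1.7). Given $p$, fix $l\ge m$ such that
$$
\frac{\nu(l-m+1)}{2m}\ge2p+1.
$$
For $e\in H_l$, we have $|\frac d{dt}\langle v,e\rangle|\le C_l\,\zeta\|v\|\|e\|$. In view of (1.3), there is $c_0\in(0,\frac12)$ such that
$$
\int_a^b\zeta\le2c_0\quad\Longrightarrow\quad\|U_{a,b}\|\le2,\quad\bigl\|(\mathsf P_{H_l}U_{a,b}-1)|_{H_l}\bigr\|\le\tfrac12. \tag{4.1}
$$
Define stopping times by $t_0=0$ and $\int_{t_j}^{t_{j+1}}\zeta=c_0$, and put $q_j=\int_{t_j}^{t_{j+1}}Q_F$.

*Step 1: One interval.* Let $R_0=2+\|w_0\|_\sigma+N(F)$. We claim that
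$$
\mathbb E\,e^{pq_0}\le CR_0^C. \tag{4.2}
$$
Let $y\ge1$. By (1.1) and (1.2), outside an event of probability $Ce^{-2py}$ we have
$$
\sup_{[0,1]}\|w\|_\sigma\le R_1:=C(R_0+y)^C.
$$
Put $R=R_1^{C'}e^{\theta y}$ and $\tau=R^{-4}$, where $C'$ is large and $\theta>0$ is small. Let $b$ be the first multiple of $\tau$ exceeding $t_1$. Then $2\tau\le b\le1$ and $\int_0^b\zeta\le2c_0$.

Consider the space $W=U_{\tau,b}^*H_l$. For each fixed value of $b$, it depends only on $w(\tau)$ and the noise after time $\tau$. By (4.1), $\|U_{\tau,b}^*e\|\ge\|e\|/2$ for $e\in H_l$. Thus $\dim W=l$, and (1.4) gives $N(W)\le R$ if $C'$ is large. Moreover, for $v\in F$,
$$
\|U_{0,b}v\|\ge\sup_{e\in H_l,\,\|e\|=1}\langle U_{0,\tau}v,U_{\tau,b}^*e\rangle\ge\tfrac12\|\mathsf P_WU_{0,\tau}v\|.
$$

If $q_0\ge y$, then (1.3) gives $J_F(b)\le Ce^{-\nu y/2}$, and therefore $s_*\le Ce^{-\nu y/(2m)}$. We apply Proposition 1.5 for each of the at most $R^4$ possible values of $b$. For every $p'$, this yields
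$$
\mathbb P\{q_0\ge y\}\le Ce^{-2py}+CR^{C+4}e^{-(2p+1)y}+C_{p'}R^{4-p'}.
$$
Choose $\theta=1/(C+4)$ and then $p'$ large. The right-hand side is then at most $C(R_0+y)^Ce^{-2py}$, and (4.2) follows.

*Step 2: Iteration.* Let $J$ be the number of indices $j$ with $t_j<1$, so that $J\le CY_0^{2/3}$. Let $\bar R=2+\sup_{[0,1]}\|w\|_\sigma$. For $1\le j<J$, we have $t_j-t_{j-1}\ge c\bar R^{-4/3}$. Hence (1.3) and (1.5) give
$$
N(F_{t_j})\le C(\bar R+q_{j-1})^C.
$$
By the strong Markov property and (4.2), $\mathbb E(e^{pq_j}|\mathcal F_{t_j})\le K_j$, where $K_j$ is $\mathcal F_{t_j}$-measurable and
$$
K_0=CR_0^C,\qquad K_j\le C\bar R^Ce^{q_{j-1}}\quad(1\le j<J).
$$
The stopped product $\prod_{j<J}e^{pq_j}K_j^{-1}$ has expectation at most $1$. The Cauchy–Schwarz inequality therefore gives
$$
\mathbb E\exp\Bigl(\frac{p-1}2\int_0^1Q_F\Bigr)\le\bigl(K_0\,\mathbb E\,(C\bar R^C)^J\bigr)^{1/2}.
$$
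By (1.2) and Young's inequality, for any $\gamma'>0$ we have
$$
J\log(C\bar R^C)\le\gamma'Y_0+C\log^3(2+\|w_0\|_\sigma).
$$
Since $p$ is arbitrary, (1.7) follows from (1.1).

*Step 3: Initial states in $H$.* Let $F=H_m$. By (4.1), $J_F(t_1)\ge2^{-m}$, and so $q_0\le C$ by (1.3). Hölder's inequality gives $t_1\ge cY_0^{-2}$. Applying (1.2) and (1.5) on $[t_1/2,t_1]$, we obtain
$$
\|w(t_1)\|_\sigma+N(F_{t_1})\le CY_0^C.
$$
It remains to apply (1.7) at the stopping time $t_1$, with a smaller $\gamma$, and to use (1.1). ∎

## 5 Appendix

We use the following Sobolev product estimates:
$$
\|L_yv\|_{r-1}+\|L_y^*v\|_{r-1}\le C\|y\|_7\|v\|_r\qquad(0\le r\le7), \tag{5.1}
$$
$$
\|B(a,b)\|_{r-1}\le C_r\|a\|_r\|b\|_r\quad(r>0),\qquad \|B(a,b)\|_{-5/4}\le C\|a\|\|b\|. \tag{5.2}
$$

### 5.1 Proof of Lemma 1.3

For small $\gamma$, Itô's formula and the exponential supermartingale inequality give
$$
\mathbb E\,e^{\gamma\|w(1)\|^2}\le Ce^{\gamma e^{-\nu}\|w_0\|^2},\qquad \mathbb E\,e^{\gamma Y_0}\le Ce^{C\gamma\|w_0\|^2};
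$$
see [KS12, Section 2.4] and [HM06]. The term $z^0$ is handled by Fernique's theorem, since it is continuous in $H^\sigma$ for $\sigma<\alpha$. Iterating the first bound, we control an exponential moment of $\sum_{t\le n}\|w(t)\|^2$, and also one of $\mu$. Combining this with the second bound, the Markov property and the Cauchy–Schwarz inequality gives (i).

To prove (ii), write Duhamel's formula for $w-z^0$. By (5.2), a bound for $w$ in $H^r$ on a time interval gives a bound in $H^{\min(r+1/2,\sigma)}$ on a slightly shorter interval. The new bound is polynomial in the old one, in $Y_0$, and in the inverse of the time lost. Starting from $r=0$, we reach $\sigma$ in finitely many steps. If $w_0\in H^\sigma$, no time is lost.

For (iii), we use the following known result: under (N), the transition probabilities $P_t$, $t>0$, are strong Feller and topologically irreducible on $H^{\alpha-3/2}$ [FM95, F99, BBP22]. By the theorems of Khasminskii and Doob, the stationary measure is unique and all transition probabilities are equivalent to it [DZ96, Chapter 4]. As a composition of two strong Feller kernels, $P_{1/2}$ is continuous in total variation.

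For each realisation of the noise, the map $w_0\mapsto w(1/2)$ is continuous from a ball of $H$, with the weak topology, to $H^{\alpha-3/2}$. This follows from the usual energy estimate for the difference of two velocity fields, combined with (1.2) and interpolation. Hence $w_0\mapsto P_1(w_0,\cdot)$ is continuous in total variation on this weakly compact ball, which proves (iii). ∎

### 5.2 Proof of Lemma 1.4

For $\|u\|=1$, we have $\langle B(w,u),u\rangle=0$ and
$$
|\langle B(u,w),u\rangle|\le C\|w\|_1\|u\|_1^{1/2}\le\frac\nu2\|u\|_1^2+C\zeta.
$$
The trace formula $\frac d{dt}\log J_F=\sum_i\langle(\nu\Delta-L_w)u_i,u_i\rangle$ now gives (1.3). The lower bound for singular values follows by dividing the Jacobian by $\|U_{a,b}\|^{m-1}$.

Suppose that $\|w\|_\sigma\le R$. By (5.1),
$$
\frac d{dt}\|v\|_r^2+\nu\|v\|_{r+1}^2\le CR^2\|v\|_r^2,
$$
and (1.4) follows in the usual way. The quotient $q=\|v\|_1^2/\|v\|^2$ satisfies the log-convexity inequality of [BT73]:
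$$
\dot q\le\frac{\|L_wv\|^2}{2\nu\|v\|^2}\le CR^2q.
$$
In particular, the operators $U_{a,b}$ are injective.

Under the hypothesis of (1.5), estimate (1.3) shows that the integral over $[a,b]$ of the Dirichlet quotient of the transported subspace is at most $C_mR^2$. That quotient is therefore at most $C_mR^4$ at some time in $[b-R^{-2},b-R^{-2}/2]$. From that time until $b$, every solution in the subspace satisfies $q\le C_mR^4$. Hence $\|v(b-R^{-4})\|\le C_m\|v(b)\|$, and the second inequality in (1.4) gives (1.5). The adjoint equation satisfies the same estimates in reversed time. ∎
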